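\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand\RR{\mathbb{R}}
\newcommand\NN{\mathcal{N}}
\newcommand\EE{\mathcal{E}}
\newcommand\norm[1]{\lVert#1\rVert}
\DeclareMathOperator{\sch}{sc}
\DeclareMathOperator{\dist}{dist}

\title{Floquet bundles for one-dimensional parabolic equations with measurable coefficients, with applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider uniformly parabolic equations in divergence form on an interval, with coefficients that are only bounded and measurable in both time and space. We prove that a nontrivial solution has finitely many zeros at every positive time, each of finite order, and that it cannot vanish in finite time or decay faster than exponentially. We then construct a complete family of one-dimensional, exponentially separated Floquet bundles. As applications, these equations are null controllable from any set of positive measure, and bounded solutions of time-periodic quasilinear equations with no-flux boundary conditions converge to periodic solutions.
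\end{abstract}

\section{Introduction}

This paper is concerned with the zeros and the Floquet theory of the equation
\begin{equation}\label{eq}
u_t=(au_x+b_1u)_x+b_2u_x+b_0u,\qquad 0<x<1,
\end{equation}
with either the Dirichlet condition $u=0$ or the no-flux condition $au_x+b_1u=0$ at both ends. The unknown may describe a population in a water column whose mixing rate $a$ changes with depth and with time. Our only assumption is that the coefficients are real measurable functions of $(t,x)\in\RR\times(0,1)$ and that, for some $\Lambda\ge1$,
\[
{\bf (A)}\qquad \Lambda^{-1}\le a\le\Lambda,\qquad |b_0|,\ |b_1|,\ |b_2|\le\Lambda .
\]

Equation \eqref{eq} is the continuum version of a cooperative tridiagonal system. Indeed, discretizing its principal part with mesh $h$ gives
\[
\dot u_i=h^{-2}\big[a_{i+1/2}(t)(u_{i+1}-u_i)-a_{i-1/2}(t)(u_i-u_{i-1})\big].
\]
For tridiagonal systems, Smillie \cite{Smillie} and Smith \cite{Smith} used the number of sign changes to prove convergence in the autonomous and periodic cases. Fang, Gyllenberg and Wang \cite{FGW} used it to construct exponentially separated Floquet bundles for general time dependence. Their theory puts no restriction on how the couplings vary from one site to the next, but it is a theory in fixed finite dimension. It is natural to ask whether it survives in the continuum, where such couplings become a measurable coefficient $a(t,x)$.

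The known continuum theory needs a regular leading coefficient. The number of sign changes does not increase in time, by work of Sturm, Nickel \cite{Ni} and Matano \cite{Ma}, but this says nothing while that number is infinite. Angenent \cite{An} proved that it is finite at positive times when the leading coefficient is sufficiently differentiable; see also \cite{Chen}. Chow, Lu and Mallet-Paret \cite{CLM1,CLM2} constructed Floquet bundles for equations with principal part $u_{xx}$. For measurable coefficients, H\'uska, Pol\'a\v cik and Safonov \cite{HPS} obtained the first bundle, the one of positive solutions, in any space dimension.

The obstacle is unique continuation. Backward uniqueness holds when the leading coefficients are Lipschitz in time \cite{LM}, and under an Osgood condition \cite{DP}. With two space variables it fails even for H\"older coefficients \cite{Mi}. The same obstacle appears in control theory. Null controllability follows from Carleman estimates when the leading coefficients are regular \cite{FI}. In one space dimension it was proved for coefficients of bounded variation by Fern\'andez-Cara and Zuazua \cite{FZ}, and for measurable coefficients \emph{independent of time} by Alessandrini and Escauriaza \cite{AE}. To our knowledge, finiteness of the zero number, backward uniqueness and null controllability were all open under (A), even for $u_t=(a(t,x)u_x)_x$.

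The first part of the paper proves that one space dimension needs no regularity at all. Under (A), a nontrivial solution stays nontrivial, decays at most exponentially, and has finitely many zeros at every positive time, each of finite order. The number of zeros and their orders are bounded explicitly in terms of the decay of the $L^2$ norm (Theorem \ref{main}). From this we derive the full Floquet theory. For each $n\ge0$ there is an entire solution with exactly $n$ zeros at all times, unique up to a factor. These solutions are complete in $L^2$, and the corresponding bundles are exponentially separated with constants depending only on $n$ and $\Lambda$ (Theorems \ref{complete} and \ref{separation}).

The proof uses no Carleman estimate or frequency monotonicity formula. We study the distance from the solution to the cone of functions with at most $n$ sign changes. After time $T$ this distance is at most $e^{-cn^2T}$, relative to the initial norm. On the other hand, a solution inside the cone cannot become small on an interval faster than the rate $e^{-Cn^2\tau}$ in time $\tau$, up to lower-order factors. We obtain this lower bound from a determinant of solutions and the Harnack inequality. For $\tau$ much smaller than $T$, the two bounds force the nodal intervals responsible for the extra sign changes to be extremely short. They then lose their mass so fast that they disappear in finite time.

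Several ingredients are classical. The determinant is that of Karlin and McGregor \cite{KM}. The oscillation of singular vectors goes back to Kellogg and to Gantmacher and Krein \cite{GK}, and comparison with an alternating function goes back to Chebyshev. The construction of Floquet solutions as limits follows \cite{CLM2,FGW}, and the use of nested invariant cones follows Tere\v s\v c\'ak \cite{Ter}; see \cite{CZZ} for a recent account.

In the second part we give two applications. Equation \eqref{eq} is null controllable in any time from any subset of $(0,1)$ of positive measure (Theorem \ref{control}). Also, the convergence theorems of Smith \cite{Smith} and of Chen and Matano \cite{CM} extend to time-periodic quasilinear equations with measurable coefficients and no-flux conditions (Theorem \ref{nonlinear}).

Section 2 contains the results on zeros and unique continuation. The Floquet solutions are constructed in Section 3, and their exponential separation is proved in Section 4. The applications are in Section 5.

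\section{Zero Number and Unique Continuation}

Let $X=L^2(0,1)$, with norm $\norm\cdot$, and write $\norm\cdot_1$ for the $H^1$ norm. In the Dirichlet case put $V=H^1_0(0,1)$ and $\Omega=(0,1)$. In the no-flux case put $V=H^1(0,1)$ and $\Omega=[0,1]$. A solution on $[s,\infty)$ is a function $u\in C([s,\infty);X)\cap L^2_{\rm loc}([s,\infty);V)$ with $\langle u_t,w\rangle=-\mathfrak a_t(u,w)$ for $w\in V$, where
\[
\mathfrak a_t(u,w)=\int_0^1(au_x+b_1u)w_x-(b_2u_x+b_0u)w\,dx .
\]
We write $u(t)=\Phi(t,s)u(s)$. After reversal of time, $\Phi(t,s)^*$ is the solution operator of an equation of the same class. Hence every result below also applies to the adjoint equation. Constants $c,C,C_1,C_2,C_3$ depend only on $\Lambda$ unless stated otherwise.

Multiplying solutions by $e^{-\mu t}$, with $\mu=2\Lambda^3+\Lambda+1$, replaces $b_0$ by $b_0-\mu$ and gives
\begin{equation}\label{coercive}
\mathfrak a_t(w,w)\ge\kappa\norm w_1^2,\qquad \kappa=1/(2\Lambda).
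\end{equation}
This changes only the constants in our theorems. \emph{We assume \eqref{coercive} in all proofs, and in the statements of the lemmas.} Then $\norm{u(t)}$ is nonincreasing, and as long as $u(t)\ne0$,
\begin{equation}\label{freq}
\frac d{dt}\log\norm{u(t)}\le-\kappa Q(t)\quad\text{a.e.},\qquad Q(t)=\frac{\norm{u(t)}_1^2}{\norm{u(t)}^2}\ge1 .
\end{equation}
Thus, if $\log\norm u$ drops by at most $F$ over a time interval of length $\tau$, that interval contains a time $s$ with $Q(s)\le F/(\kappa\tau)$.

For an interval $B$, let $\lambda B$ be the concentric interval with $\lambda$ times its length. Fix a smooth function $0\le\phi_B\le1$, supported in $\frac14B$ and equal to $1$ on $\frac18B$, by rescaling a single profile. We use the following standard facts; see \cite[Chapter III]{LSU} and \cite{Ar,AS}. Estimates up to the boundary reduce to interior ones by reflection.

\begin{itemize}
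\item[(P1)] On compact subsets of $(s,\infty)\times[0,1]$, a solution has H\"older norm at most a constant times $\norm{u(s)}$, uniformly over the class (A). Moreover $\norm{\Phi(t,s)\varphi}_\infty\le C\norm\varphi_\infty$. For $\varphi\in V\cap C^\infty[0,1]$ we have $\norm{\Phi(t,s)\varphi-\varphi}_\infty\to0$ as $t-s\to0$.
\item[(P2)] There is $\gamma=\gamma(\Lambda)\in(0,1)$ with the following property. Let $B\subset(0,1)$ have radius $\rho$, and let $w$ solve \eqref{eq} in $B$ with zero boundary values and $w(s)=\phi_B$. Then $w(t)\ge\gamma$ on $\frac12B$ for $\rho^2\le t-s\le2\rho^2$. This follows by scaling from H\"older continuity up to the initial time and the Harnack inequality.
\item[(P3)] If coefficients satisfying (A) converge almost everywhere and the initial data converge in $X$, then the solutions converge in $X$, locally uniformly for $t\ge s$. They also converge uniformly in $x$ for $t>s$. In particular, we may approximate by mollified coefficients.
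\item[(P4)] For smooth coefficients, solutions are smooth for $t>s$, and $\Phi(t,s)$ is injective \cite{LM}.
\end{itemize}

For $0=\xi_0\le\xi_1\le\dots\le\xi_{n+1}=1$ and $\sigma=\pm1$, consider the closed convex cone
\[
K(\xi,\sigma)=\{\varphi\in X:\ \sigma(-1)^i\varphi\ge0\text{ a.e. on }(\xi_i,\xi_{i+1}),\ 0\le i\le n\}.
\]
Let $K_n$ be the union of these cones, and define
\[
d_n(\varphi)=\dist(\varphi,K_n),\qquad \sch(\varphi)=\min\{n:\varphi\in K_n\}\in\{0,1,\dots,\infty\}.
\]
The distance from $\varphi$ to $K(\xi,\sigma)$ is continuous in $\xi$. So $d_n(\varphi)$ is attained, and $K_n$ is closed.

Now let $\varphi$ be continuous. We write $Z(\varphi)$ for its number of zeros in $\Omega$, and call the components of $\{x\in(0,1):\varphi(x)\neq0\}$ its \emph{lobes}. We say that $\varphi$ \emph{weakly alternates} on $x_0<\dots<x_k$ if the numbers $(-1)^i\varphi(x_i)$ are all nonnegative or all nonpositive. It \emph{alternates} if, in addition, none of them is zero. Thus $\varphi\notin K_n$ exactly when $\varphi$ alternates on some $n+2$ points.

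The following is the main theorem of the paper.

\begin{theorem}\label{main}
Assume {\rm(A)}, and let $u$ be a solution of \eqref{eq} on $[0,\infty)$ with $u(0)\ne0$.
\begin{itemize}
\item[\rm(i)] $u(t)\ne0$ for every $t>0$, and $\liminf_{t\to\infty}t^{-1}\log\norm{u(t)}>-\infty$.
\item[\rm(ii)] $Z(u(t))$ is finite for every $t>0$. If $0\le s<t$ and $u(s)\in K_n$, then $u(t)$ does not weakly alternate on any $n+2$ points of $\Omega$. In particular,
\[
\sch(u(t))\le Z(u(t))\le\sch(u(s)).
\]
\item[\rm(iii)] Let $0<T\le1$ and put
\[
\NN=\Big(\frac1T\log^+\frac{\norm{u(0)}}{\norm{u(T)}}\Big)^{1/2}+\frac1T\log\frac eT .
\]
Then $Z(u(T))\le C\NN$. Moreover, for every interval $J\subset(0,1)$ of length $r$ and every measurable $\omega\subset J$ with $|\omega|\ge7r/8$,
\begin{equation}\label{order}
\norm{u(T)}_{L^2(\omega)}\ge e^{-C\NN^2T}\,r^{C\NN}\,\norm{u(T)} .
\end{equation}
\end{itemize}
\end{theorem}

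\begin{remark}
By \eqref{order}, $u(T,\cdot)$ vanishes to order at most $C\NN$, in the $L^2$ sense, at every point. The solutions $e^{-k^2\pi^2t}\sin k\pi x$ of the heat equation show that the first term of $\NN$ has the right size for the bound on $Z$. The theorem concerns solutions satisfying the boundary conditions; we make no claim about local solutions.
\end{remark}

The proof needs several lemmas. The first two give upper bounds for $d_n$.

\begin{lemma}\label{nearest}
\begin{itemize}
\item[\rm(i)] If $\varphi\in V$ and $v$ is a nearest point of $K_n$ to $\varphi$, then $\varphi-v=\varphi\mathbf 1_U$, where $U$ is a union of lobes of $\varphi$.
\item[\rm(ii)] Let the coefficients be smooth, let $t$ be later than the initial time, and let $e=u(t)\mathbf 1_U$ be given by {\rm(i)} for $\varphi=u(t)$. Then the upper right Dini derivative satisfies
\[
D^+d_n(u(t))^2\le-2\kappa\norm e_1^2 .
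\]
\item[\rm(iii)] For all coefficients in the class, $d_n(u(t))$ is nonincreasing. In particular, $\Phi(t,s)K_n\subset K_n$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The point $v$ is the projection of $\varphi$ on some $K(\xi,\sigma)$. So $v=\varphi$ where $\varphi$ has the prescribed sign, and $v=0$ elsewhere. Suppose $v$ does not vanish a.e. on a lobe $L$. Then $L$ meets an interval of the partition whose prescribed sign is that of $\varphi$ on $L$. Enlarge this interval to contain $L$, and shrink the others. This shows that the function equal to $\varphi$ on $L$ and to $v$ elsewhere lies in $K_n$. By minimality, $v=\varphi$ on $L$.

(ii) Keep the optimal cone $K(\xi,\sigma)$ for $u(t)$ fixed. The squared distance to it is differentiable on $X$, with gradient $2e$ at $u(t)$. It is at least $d_n^2$ everywhere, with equality at $u(t)$. By (i), $e\in V$. Also $e=u$ and $e_x=u_x$ on $U$, while $e=e_x=0$ a.e. off $U$. Therefore
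\[
D^+d_n(u(t))^2\le2\langle u_t,e\rangle=-2\mathfrak a_t(u,e)=-2\mathfrak a_t(e,e)\le-2\kappa\norm e_1^2 .
\]

(iii) This follows from (ii), (P3) and the continuity of $d_n$.
\end{proof}

\begin{lemma}\label{gauss}
For all $n\ge0$, $t\ge s$ and $\varphi\in X$,
\[
d_n(\Phi(t,s)\varphi)\le e^{-\kappa n^2(t-s)/3}\norm\varphi .
\]
\end{lemma}

\begin{proof}
By (P3) we may assume that the coefficients are smooth and $t>s$. Let $\sigma_1\ge\sigma_2\ge\dots>0$ be the singular values of the compact operator $S=\Phi(t,s)$. By the usual trace formula \cite[Chapter V]{Te}, the logarithmic derivative of the volume spanned by $m$ independent solutions is $-\sum_j\mathfrak a_t(\psi_j,\psi_j)$. Here the $\psi_j$ form an orthonormal basis of their span. The min-max principle gives
\[
\sum_{j=1}^m\norm{\psi_j}_1^2\ge\sum_{j=0}^{m-1}(1+\pi^2j^2)\ge m^3/3 .
\]
Hence $\sigma_m^m\le\sigma_1\cdots\sigma_m\le e^{-\kappa m^3(t-s)/3}$.

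Put $m=n+1$ and $A=SS^*$. By Lemma \ref{nearest}(iii), applied to the equation and its adjoint, $AK_n\subset K_n$. Let $\psi_1,\dots,\psi_m$ now be orthonormal eigenvectors of $A$ for its $m$ largest eigenvalues. They are linearly independent continuous functions, so $\det\psi_j(x_i)\ne0$ for some points $x_1<\dots<x_m$. The indicator functions $\chi_i$ of small disjoint intervals around these points satisfy $\det\langle\chi_i,\psi_j\rangle\ne0$, and their span lies in $K_n$.

Thus $\chi_1\wedge\dots\wedge\chi_m$ has a nonzero component in the top eigenspace of the self-adjoint operator $\bigwedge^mA$. Its normalized iterates converge to an eigenvector with eigenvalue $\sigma_1^2\cdots\sigma_m^2$. The limit is decomposable, and represents the subspace
\[
E=\lim_{k\to\infty}A^k\operatorname{span}\{\chi_1,\dots,\chi_m\}\subset K_n .
\]
So $E$ is invariant under $A$, and the eigenvalues of $A|_E$ are the $m$ largest ones. It follows that $d_n(S\varphi)\le\dist(S\varphi,E)\le\sigma_{m+1}\norm\varphi$.
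\end{proof}

We turn to lower bounds. A large determinant does not give a good bound for the inverse of a matrix, but it does for a suitable submatrix of at least half the size.

\begin{lemma}\label{minors}
Let $G$ be a $2m\times2m$ matrix with entries bounded by $C_0$ in absolute value, and let $|\det G|\ge\vartheta^{2m}>0$. Then there is a vector $y$ with $\max_l|y_l|\le2m^2C_0/\vartheta^2$ such that $Gy$ takes the values $+1$ and $-1$ alternately on an increasing sequence of at least $m+1$ indices.
\end{lemma}

\begin{proof}
Let $\Delta_p$ be the largest absolute value of a $p\times p$ minor of $G$. All $\Delta_p$ are positive, $\Delta_m\le(mC_0)^m$, and $\Delta_{2m}\ge\vartheta^{2m}$. So $\Delta_{p+1}/\Delta_p\ge\vartheta^2/(mC_0)$ for some $p$ with $m\le p<2m$. Take a submatrix that realizes $\Delta_{p+1}$. By Cramer's rule, the entries of its inverse are bounded by $mC_0/\vartheta^2$. Apply this inverse to $(1,-1,1,\dots)$, and extend the result by zeros.
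\end{proof}

\begin{lemma}\label{remez}
There is $C_1\ge1$ with the following property. Let $v$ be a solution on $[s,t]$, let $\tau=t-s$, and let $N\ge C_1/\tau$ be an integer. Suppose that $v(s)\in K_N$ and that $|v(s)|\ge h>0$ a.e. on an interval $I\subset(0,1)$ of length $\delta$. Then, for every interval $J\subset(0,1)$ of length $r$, the inequality
\[
|v(t,x)|\ge h\exp\Big(-C_1N\Big(N\tau+\log\frac1{\delta r}\Big)\Big)
\]
holds on a subset of $J$ of measure at least $r/4$.
\end{lemma}

\begin{proof}
Put $m=N+1$ and $M=4m$. Divide each interval of length $R$ into $M$ equal open \emph{cells}, of radius $\rho=R/(2M)$, numbered from left to right. Call two intervals \emph{neighbours} if their corresponding endpoints differ by at most $\min(\rho,\rho')/8$. Their cells then satisfy $\frac14B_i'\subset\frac12B_i$.

\emph{Step 1: a chain of intervals.} We claim that there are intervals $I=I_0,I_1,\dots,I_p=J$ in $(0,1)$, with consecutive ones neighbours, and times $s=t_0<\dots<t_{p+1}=t$, such that
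\begin{equation}\label{chain}
\rho_k^2\le t_{k+1}-t_k\le2\rho_k^2,\qquad p+1\le CN\Big(N\tau+\log\frac1{\delta r}\Big).
\end{equation}
Starting from $I$, repeatedly move both endpoints outwards by $\rho/8$, stopping them at $0$ and $1$. Every step but the last multiplies the length by at least $1+1/(16M)$. So we reach $(0,1)$ in at most $1+32M\log(1/\delta)$ steps, and along the way $\sum\rho_k^2\le5/M$. Do the same for $J$, and reverse that sequence.

Give each of these intervals the duration $\rho_k^2$. The total is at most $10/M$, which is at most $\tau/2$ if $C_1\ge5$. Fill the remaining time by repeating the interval $(0,1)$, with equal durations between $(2M)^{-2}$ and $2(2M)^{-2}$. This takes at most $4M^2\tau$ repetitions, and \eqref{chain} follows.

\emph{Step 2: a determinant.} Let $B_{k,i}$ be the cells of $I_k$, and let $z_l$ be the solution with $z_l(s)=\phi_{B_{0,l}}$. Fix any set $L\subset\{1,\dots,M\}$ of $2m$ indices, and put
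\[
D(t',\mathbf x)=\det\big[z_l(t',x_i)\big]_{i,l\in L},\qquad \mathbf x=(x_i)_{i\in L}.
\]
We claim that
\begin{equation}\label{det}
D(t_{k+1},\mathbf x)\ge\gamma^{2m(k+1)}\qquad\text{on }\prod_{i\in L}\tfrac12B_{k,i},\quad 0\le k\le p .
\end{equation}
By (P3) it suffices to prove this for smooth coefficients. Then $D$ is a smooth solution of $D_t=\sum_{i\in L}\mathcal L_iD$, where $\mathcal L_i$ is the operator on the right of \eqref{eq}, acting in $x_i$.

Let $\Sigma$ be the simplex on which the $x_i$ increase with $i$. On $\Sigma$ we have $D(s,\mathbf x)=\prod_{i\in L}\phi_{B_{0,i}}(x_i)\ge0$. The function $D$ vanishes where two coordinates coincide, and it satisfies the given boundary condition on the other two faces of $\Sigma$. Testing the equation with the negative part of $D$ on $\Sigma$ therefore shows that $D\ge0$ on $\Sigma$ at all times.

Suppose that $D(t_k,\mathbf x)\ge\gamma^{2mk}\prod_{i\in L}\phi_{B_{k,i}}(x_i)$ on the box $\prod_{i\in L}B_{k,i}\subset\Sigma$. This holds for $k=0$. Let $w_i$ be the solution in (P2) for the cell $B_{k,i}$ and the initial time $t_k$. The product $\gamma^{2mk}\prod_{i\in L}w_i(t',x_i)$ solves the same equation as $D$ in the box, and vanishes on its sides. The maximum principle and (P2) give \eqref{det} for this $k$. Since $\frac14B_{k+1,i}\subset\frac12B_{k,i}$ and $D\ge0$, the hypothesis holds for $k+1$. This proves the claim.

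\emph{Step 3: comparison.} By (P1), $|z_l|\le C_0$ for some $C_0=C_0(\Lambda)$. Put $\vartheta=\gamma^{p+1}$ and $\eta=h\vartheta^2/(2m^2C_0)$. Suppose that the set $\{x\in J:|v(t,x)|\ge\eta\}$ has measure less than $r/4$. Each interval $\frac12B_{p,i}$ has length $r/(2M)$. So at least $M/2=2m$ of them contain a point $x_i$ with $|v(t,x_i)|<\eta$. Let $L$ consist of $2m$ such indices.

By \eqref{det} and Lemma \ref{minors}, there is a solution $z=\sum_{l\in L}y_lz_l$ with $\eta|y_l|\le h$, whose values at time $t$ are alternately $+1$ and $-1$ on at least $N+2$ of the points $x_i$. Then $(v-\eta z)(t)$ alternates on these points, so it does not lie in $K_N$. But $z(s)$ is supported in $I$, and $\eta|z(s)|\le h\le|v(s)|$ there. Hence $(v-\eta z)(s)$ is pointwise a nonnegative multiple of $v(s)$, and lies in $K_N$. This contradicts Lemma \ref{nearest}(iii).

Finally, by \eqref{chain} and $N\tau\ge1$, the number $\eta$ is at least the lower bound in the statement once $C_1$ is large.
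\end{proof}

\begin{lemma}\label{approx}
Let $u$ be a solution on $[s,t]$ with $0\ne u(s)\in V$, and let $\tau=t-s$. Let $N\ge\max(n+2,C_1/\tau)$ be an integer. For $J$, $r$ and $\omega$ as in Theorem {\rm\ref{main}(iii)},
\[
\norm{u(s)}\le\exp\Big(C_2N\Big(N\tau+\log\frac{Q(s)}r\Big)\Big)\Big(\norm{u(t)}_{L^2(\omega)}+d_n(u(s))\Big).
\]
\end{lemma}

\begin{proof}
We have $|u(s,x)-u(s,x')|\le|x-x'|^{1/2}Q(s)^{1/2}\norm{u(s)}_\infty$. So there is an interval $I$ of length $\delta=1/(4Q(s))$, next to a maximum point of $|u(s)|$, on which
\[
|u(s)|\ge\tfrac12\norm{u(s)}_\infty\ge h:=\tfrac12\norm{u(s)} .
\]
Take a nearest point of $K_n$ to $u(s)$, and redefine it to equal $u(s)$ on the lobe containing $I$. The resulting function $v(s)$ lies in $K_{n+2}$, and $\norm{u(s)-v(s)}\le d_n(u(s))$. The corresponding solution $v$ satisfies $\norm{u(t)-v(t)}\le d_n(u(s))$.

The lower bound of Lemma \ref{remez} holds for $v(t)$ on a subset of $\omega$ of measure at least $r/8$. Integrating its square over this subset and using the triangle inequality gives the result.
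\end{proof}

The next lemma shows that a solution close enough to $K_n$ enters $K_n$ in finite time.

\begin{lemma}\label{extinction}
There is $C_3\ge12C_1$ with the following property. Let $T>0$, and let $N\ge n+2$ be an integer with $NT\ge C_3\log N$. If a solution $u$ on $[0,T]$ satisfies
\[
\norm{u(T)}>e^{-N^2T}\norm{u(0)},\qquad d_n(u(0))<e^{-C_3N^2T}\norm{u(0)},
\]
then $u(T)\in K_n$.
\end{lemma}

\begin{proof}
The hypotheses are open and the conclusion is closed. By (P3) we may therefore assume that the coefficients are smooth. Normalize $\norm{u(0)}=1$, and set
\[
\tau_k=2^{-k}T/8,\qquad N_k=2^kN,\qquad A_k=C_34^kN^2T .
\]
Let $t_0=0$ and $t_{k+1}=t_k+3\tau_k$, so that $t_k<T$ for all $k$. We prove by induction that
\begin{equation}\label{induction}
d_n(u(t_k))\le e^{-A_k}.
\end{equation}
Since $d_n(u(t))$ is nonincreasing, this will give $d_n(u(T))=0$. The case $k=0$ is a hypothesis.

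Assume \eqref{induction} for $k$. By \eqref{freq} there is $s\in(t_k,t_k+\tau_k)$ with $Q(s)\le8\cdot2^kN^2/\kappa$. Let $t\in[t_k+2\tau_k,t_{k+1}]$. Then
\[
C_1\le NT/8\le N_k(t-s)\le NT .
\]
Let $e=u(t)\mathbf 1_U$ be as in Lemma \ref{nearest}, and let $J$ be any lobe in $U$, of length $r$. Both $\norm{u(t)}_{L^2(J)}$ and $d_n(u(s))$ are at most $e^{-A_k}$. Lemma \ref{approx}, with $N_k$ in place of $N$ and $\omega=J$, gives
\[
A_k\le N^2T+\log2+C_2N_k\Big(NT+\log Q(s)+\log\frac1r\Big).
\]
Since $NT\ge\max(1,\log N)$, we have $\log Q(s)\le C2^kNT$. Dividing by $N_k$, we get
\[
C_2\log(1/r)\ge(C_3-C)2^kNT,
\]
with $C$ independent of $C_3$. For $C_3$ large, it follows that $r\le r_k:=e^{-2^kNT}$.

Thus every lobe in $U$ has length at most $r_k<1$, and $e$ vanishes at one of its endpoints. Poincar\'e's inequality gives $d_n(u(t))=\norm e\le r_k\norm e_1$. By Lemma \ref{nearest}(ii),
\[
D^+d_n(u(t))^2\le-2\kappa r_k^{-2}d_n(u(t))^2\qquad\text{on }[t_k+2\tau_k,t_{k+1}].
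\]
Hence $d_n(u(t_{k+1}))\le\exp(-A_k-\kappa\tau_kr_k^{-2})$. It remains to check that $\kappa\tau_kr_k^{-2}\ge3A_k$, that is,
\[
e^{2^{k+1}NT}\ge24\,C_3\,\kappa^{-1}8^kN^2 .
\]
The left side is at least $N^{2^{k+1}C_3}$, and $N\ge2$. So this holds for all $k\ge0$ once $C_3$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: finitely many sign changes.} Let $0<T\le1$, and suppose for now that $u(T)\ne0$. Put $F=\log(\norm{u(0)}/\norm{u(T)})$. Fix $\theta=\theta(\Lambda)\in(0,1/4]$ with $4\theta(C_3+1)\le\kappa/12$. We can choose $n\ge2$ so that $N=n+2$ satisfies
\begin{equation}\label{choice}
\theta NT\ge C_3\log N,\qquad\theta N^2T>F,\qquad N\le C\NN .
\end{equation}
Let $s=T/2-\theta T\ge T/4$. By Lemma \ref{gauss} and $N\le2n$,
\[
d_n(u(s))\le e^{F-\kappa n^2T/12}\norm{u(s)}<e^{-C_3N^2\theta T}\norm{u(s)} .
\]
Also $\norm{u(T/2)}\ge e^{-F}\norm{u(s)}>e^{-N^2\theta T}\norm{u(s)}$. Lemma \ref{extinction}, on the interval $[s,T/2]$, gives
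\begin{equation}\label{finite}
u(T/2)\in K_n,\qquad n\le C\NN .
\end{equation}

\emph{Step 2: proof of {\rm(i)}.} By continuity, $u(T)\ne0$ for small $T$. By Step 1, $u(T/2)$ is a nonzero continuous function in some $K_n$. Apply Lemma \ref{remez} with initial time $T/2$ and $J=(0,1)$. It shows that $u(t)\ne0$ for all $t>T/2$. For $t\ge T/2+1$ one fixed value of $N$ is admissible, and the lemma gives an exponential lower bound for $\norm{u(t)}$.

\emph{Step 3: proof of {\rm(ii)}.} By (i) for the adjoint equation, every $\Phi(t',s)$ has dense range in $X$. Given points $x_0<\dots<x_{n+1}$ in $\Omega$, choose $\varphi\in V\cap C^\infty[0,1]$ with $\varphi(x_i)=(-1)^i$. By (P1), $\Phi(t,t')\varphi$ has the same signs at these points for $t'<t$ close to $t$. Approximate $\varphi$ in $X$ by elements of the range of $\Phi(t',s)$, and use (P1) again. We obtain a solution $z$ on $[s,t]$ with $(-1)^iz(t,x_i)>0$ for all $i$.

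Suppose $u(s)\in K_n$. Since $u(t)\ne0$, the function $u$ satisfies the hypotheses of Lemma \ref{extinction} on $[s,t]$ for some large $N$. So do $u\pm\varepsilon z$ for small $\varepsilon>0$. Hence both $(u\pm\varepsilon z)(t)$ lie in $K_n$. If $u(t)$ weakly alternated on the points $x_i$, one of these two functions would alternate on them, which is impossible.

A function with $n+1$ zeros weakly alternates on these zeros together with any further point. Thus $Z(u(t))\le n$. The inequality $\sch\le Z$ is clear. Finiteness of $Z(u(t))$ follows from \eqref{finite} with $T=\min(t,1)$.

\emph{Step 4: proof of {\rm(iii)}.} The bound on $Z(u(T))$ follows from \eqref{finite} and (ii). By \eqref{freq} and \eqref{choice}, there is $s'\in(T/2,3T/4)$ with $Q(s')\le4F/(\kappa T)\le CN^2$. Moreover $d_n(u(s'))=0$ and $N(T-s')\ge C_1$. Since $\log Q(s')\le CNT$ by \eqref{choice}, Lemma \ref{approx} gives
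\[
\norm{u(T)}\le\norm{u(s')}\le e^{CN^2T}r^{-CN}\norm{u(T)}_{L^2(\omega)} .
\]
This is \eqref{order}.
\end{proof}

\section{Floquet Solutions and Spaces}

A solution is called \emph{entire} if it is defined for all $t\in\RR$. An entire solution of the adjoint equation is a function $w$ with $w(s)=\Phi(t,s)^*w(t)$ for all $s\le t$. The pairing of a solution with an adjoint solution is constant in time. From now on, constants with subscript $n$ depend only on $n$ and $\Lambda$.

We first record two uniform consequences of Section 2.

\begin{lemma}\label{uniform}
For each $n$ there is $\varepsilon_n\in(0,1)$ such that every solution $v$ on $[s-1,\infty)$ with $0\ne v(s-1)\in K_n$ has the following properties:
\begin{itemize}
\item[\rm(i)] $\norm{v(s+1)}\ge\varepsilon_n\norm{v(s)}$;
\item[\rm(ii)] $\Phi(s+1,s)(v(s)+\chi)\in K_n$ whenever $\norm\chi\le\varepsilon_n\norm{v(s)}$.
\end{itemize}
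\end{lemma}

\begin{proof}
(i) Put $g(t)=\norm{v(t)}/\norm{v(s+1)}$. Apply Lemma \ref{approx} on $[t,s+1]$, with $\omega=J=(0,1)$ and a fixed $N\ge\max(n+2,C_1)$. It gives $g(t)\le(L_nQ(t))^{L_n}$ for a.e. $t\in(s-1,s)$, with some constant $L_n\ge1$. By \eqref{freq},
\[
\frac d{dt}\,g^{-1/L_n}\ge\frac{\kappa Q}{L_n}\,g^{-1/L_n}\ge\frac\kappa{L_n^2}.
\]
Integrating over $(s-1,s)$, we obtain $1/g(s)\ge\varepsilon':=(\kappa/L_n^2)^{L_n}$.

(ii) Let $u$ be the solution with $u(s)=v(s)+\chi$, where $\norm\chi\le\varepsilon\norm{v(s)}$ and $\varepsilon\le\varepsilon'/2$. Then
\[
\norm{u(s+1)}\ge(\varepsilon'/3)\norm{u(s)},\qquad d_n(u(s))\le2\varepsilon\norm{u(s)}.
\]
Lemma \ref{extinction} applies with $T=1$, if we first take $N$ large and then $\varepsilon$ small, both depending only on $n$ and $\Lambda$.
\end{proof}

\begin{proposition}\label{spaces}
There are entire solutions $p_0,p_1,\dots$ of \eqref{eq} and entire solutions $q_0,q_1,\dots$ of the adjoint equation such that, for all $t$,
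\[
\langle p_j(t),q_k(t)\rangle=\delta_{jk},\qquad Z(p_n(t))=\sch(p_n(t))=Z(q_n(t))=\sch(q_n(t))=n .
\]
The spaces
\[
E_n(t)=\operatorname{span}\{p_0(t),\dots,p_n(t)\},\qquad F_n(t)=\{q_0(t),\dots,q_n(t)\}^\perp
\]
satisfy $X=E_n(t)\oplus F_n(t)$, $E_n(t)\subset K_n$ and $F_n(t)\cap K_n=\{0\}$. Moreover, $\Phi(t,s)E_n(s)=E_n(t)$ and $\Phi(t,s)F_n(s)\subset F_n(t)$.
\end{proposition}

\begin{proof}
For an integer $j\ge1$, consider the solutions on $[-j,\infty)$ whose value at time $-j$ is a polynomial of degree at most $n$. They take values in $K_n$. By Theorem \ref{main}(i), their values at time $0$ form a space of dimension $n+1$. These spaces increase with $n$, so we can choose nested bases that are orthonormal at time $0$.

By Lemma \ref{uniform}(i), each basis element is bounded on every compact time interval, uniformly for large $j$. By (P1) and a diagonal argument, the basis elements converge along a subsequence to entire solutions. We obtain spaces $\EE_0\subset\EE_1\subset\cdots$ of entire solutions with values in $K_0,K_1,\dots$, and $\dim\EE_n=n+1$. By Theorem \ref{main}(i), the space $E_n(t)=\{v(t):v\in\EE_n\}$ has dimension $n+1$ for every $t$. Construct $\EE_n^*$ and $E_n^*(t)$ in the same way for the adjoint equation, and put $F_n(t)=E_n^*(t)^\perp$. The invariance statements follow at once.

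Let $\varphi\ne0$ have $\sch(\varphi)=j\le n$, with cut points $0<\xi_1<\dots<\xi_j<1$. Choose $0\ne w\in E_j^*(t)$ vanishing at these points. By Theorem \ref{main}(ii), $w$ has no other zeros in $\Omega$. It changes sign at each $\xi_i$. Otherwise it would weakly alternate on the $j+2$ points consisting of $\xi_1,\dots,\xi_j$ and one nearby point on each side of $\xi_i$. Hence $\langle\varphi,w\rangle\ne0$, and $\varphi\notin F_n(t)$. So $F_n(t)\cap K_n=\{0\}$, and counting dimensions gives $X=E_n(t)\oplus F_n(t)$.

The pairing between $\EE_n$ and $\EE_n^*$ is therefore nondegenerate for every $n$. Choose $p_n\in\EE_n$ annihilating $\EE_{n-1}^*$ and $q_n\in\EE_n^*$ annihilating $\EE_{n-1}$, with pairing $1$; here $\EE_{-1}=\EE_{-1}^*=\{0\}$. Then $p_n(t)$ lies in $K_n$, and for $n\ge1$ not in $K_{n-1}$. By Theorem \ref{main}(ii) it has exactly $n$ zeros. The same argument applies to $q_n$.
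\end{proof}

We call the $p_n$ the \emph{Floquet solutions} of \eqref{eq}, and $E_n(t)$, $F_n(t)$ its \emph{Floquet spaces}. Their uniqueness is proved in the next section.

\begin{theorem}\label{complete}
For every $t$, each of the families $\{p_n(t)\}_{n\ge0}$ and $\{q_n(t)\}_{n\ge0}$ spans a dense subspace of $X$.
\end{theorem}

\begin{proof}
If $\varphi$ is orthogonal to every $q_n(t)$, then $\Phi(t+1,t)\varphi\in F_n(t+1)$ for every $n$. By Theorem \ref{main}(ii), this function also lies in some $K_n$. So it is zero, and $\varphi=0$ by Theorem \ref{main}(i). The statement for the $p_n$ is the same statement for the adjoint equation.
\end{proof}

\section{Floquet Bundles and Exponential Separation}

\begin{theorem}\label{separation}
For each $n$ there are $L_n,\nu_n>0$ with the following property. Let $v$ be a solution on $[s-1,\infty)$ with $0\ne v(s-1)\in K_n$, for instance a nonzero element of $\EE_n$. Let $f$ be a solution with $f(s)\in F_n(s)$. Then
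\[
\frac{\norm{f(t)}}{\norm{v(t)}}\le L_ne^{-\nu_n(t-s)}\frac{\norm{f(s)}}{\norm{v(s)}},\qquad t\ge s .
\]
\end{theorem}

\begin{proof}
Write $\varepsilon=\varepsilon_n$. We first show that
\begin{equation}\label{angle}
\norm{\psi-\varphi}\ge\tfrac\varepsilon2\norm\varphi\qquad\text{for }\psi\in\Phi(t,t-1)K_n\text{ and }\varphi\in F_n(t).
\end{equation}
We may assume $\varphi,\psi\ne0$. If $\norm{\psi-\varphi}\le\varepsilon\norm\psi$, then Lemma \ref{uniform}(ii) gives $\Phi(t+1,t)\varphi\in K_n\cap F_n(t+1)=\{0\}$, contrary to Theorem \ref{main}(i). So $\norm\psi\le\varepsilon^{-1}\norm{\psi-\varphi}$, and \eqref{angle} follows from the triangle inequality.

Assume $f\ne0$. Put $R(t)=\norm{f(t)}/\norm{v(t)}$ and
\[
\rho(t)=\max\{\rho\ge0:\ v(t)+\lambda f(t)\in K_n\text{ for all }|\lambda|\le\rho\}.
\]
This is finite, because $K_n$ is a closed cone that does not contain $f(t)$. It is nondecreasing in $t$, and Lemma \ref{uniform}(ii) gives $\rho(s+1)\ge\varepsilon/R(s)$.

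For $t\ge s$ let $\psi_\pm=v(t+1)\pm\rho(t)f(t+1)$. Both $\psi_\pm$ and $v(t+1)$ lie in $\Phi(t+1,t)K_n$. Applying \eqref{angle} to them gives, respectively,
\[
\norm{v(t+1)}\ge\tfrac\varepsilon2\rho(t)\norm{f(t+1)},\qquad\norm{\psi_\pm}\ge\tfrac\varepsilon2\rho(t)\norm{f(t+1)} .
\]
The second inequality and Lemma \ref{uniform}(ii), applied to $\psi_\pm$, show that $\rho(t+2)\ge(1+\varepsilon^2/2)\rho(t)$. The first says that $\rho(t)R(t+1)\le2/\varepsilon$. Hence, for $t\ge s+2$,
\[
R(t)\le2\varepsilon^{-2}(1+\varepsilon^2/2)^{-\lfloor(t-s-2)/2\rfloor}R(s).
\]
For $s\le t\le s+2$ we have $R(t)\le\varepsilon^{-2}R(s)$, by Lemma \ref{uniform}(i) and the monotonicity of the norms.
\end{proof}

\begin{corollary}\label{asymptotics}
\begin{itemize}
\item[\rm(i)] For every nontrivial solution $u$ on $[0,\infty)$ there are $n\ge0$ and $\alpha\ne0$ such that
\[
\norm{u(t)-\alpha p_n(t)}=O(e^{-\nu_nt})\norm{p_n(t)},
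\]
and $Z(u(t))=n$ for all large $t$.
\item[\rm(ii)] Every entire solution with values in $K_n$ is a linear combination of $p_0,\dots,p_n$. Every entire solution with exactly $n$ zeros at all times is a multiple of $p_n$.
\item[\rm(iii)] For $t\ge s$, and with a suitable constant $L_n$,
\[
L_n^{-1}e^{-C(n+1)^2(t-s)}\le\frac{\norm{p_n(t)}}{\norm{p_n(s)}}\le L_ne^{(C-cn^2)(t-s)} .
\]
\end{itemize}
\end{corollary}

\begin{proof}
(i) By Theorem \ref{complete} there is a least $n$ with $\alpha=\langle u(0),q_n(0)\rangle\ne0$. Then $u(t)-\alpha p_n(t)\in F_n(t)$, and Theorem \ref{separation} gives the estimate. By Lemma \ref{uniform}(ii), $u(t)\in K_n$ for large $t$. If $n\ge1$, then $u(t)$ is a nonzero element of $F_{n-1}(t)$, so it is not in $K_{n-1}$. Now use Theorem \ref{main}(ii).

(ii) Let $u\ne0$ be entire with values in $K_n$. Write $u=v+f$, with $v\in\EE_n$ and $f(t)\in F_n(t)$ for all $t$. By \eqref{angle}, $\norm{f(s)}\le2\varepsilon_n^{-1}\norm{u(s)}$ for all $s$. Apply Theorem \ref{separation} to the pair $u,f$ and let $s\to-\infty$. This gives $f=0$. If $u$ has exactly $n$ zeros at all times, the proof of (i) shows that its coefficients along $p_0,\dots,p_{n-1}$ vanish.

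(iii) By Lemma \ref{uniform}(i) and \eqref{freq}, the quotient $Q$ for $p_n$ is bounded in terms of $n$ and $\Lambda$ at some time $s'\in(s-2,s-1)$. Lemma \ref{approx} on $[s',t]$, with $\omega=J=(0,1)$ and $N=\max(n+2,\lceil C_1\rceil)$, gives the lower bound.

For the upper bound we may assume $n\ge1$ and $t\ge s+1$. Let $\psi$ be the image under $\Phi(t,t-1)$ of a nearest point of $K_{n-1}$ to $p_n(t-1)$. Since $p_n(t)\in F_{n-1}(t)$, inequality \eqref{angle} gives
\[
\norm{p_n(t)}\le2\varepsilon_{n-1}^{-1}\norm{\psi-p_n(t)}\le2\varepsilon_{n-1}^{-1}d_{n-1}(p_n(t-1)).
\]
Lemma \ref{gauss} finishes the proof.
\end{proof}

Now let $Y$ be any translation-invariant set of coefficient quadruples satisfying (A), with the topology of local convergence in measure. Denote the time translation by $y\cdot t$. Let $W_n(y)$ be the line spanned by $p_n(0)$ for the equation with coefficients $y$. Likewise, let $E_n(y)$ and $F_n(y)$ be its Floquet spaces at time $0$. We call the families $W_n(y)$, $y\in Y$, the \emph{Floquet bundles}.

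\begin{corollary}\label{bundles}
The spaces $W_n(y)$, $E_n(y)$ and $F_n(y)$ depend continuously on $y$, and $\Phi(t,0;y)W_n(y)=W_n(y\cdot t)$. The splitting
\[
X=\big(W_0(y)\oplus\dots\oplus W_n(y)\big)\oplus F_n(y)
\]
is exponentially separated, uniformly in $y$. If the coefficients are $T$-periodic, then $p_n(t+T)=\alpha_np_n(t)$ with $\alpha_0>\alpha_1>\dots>0$, and the eigenfunctions $p_n(0)$ of the period map are complete in $X$.
\end{corollary}

\begin{proof}
Corollary \ref{asymptotics}(ii) shows that the spaces are well defined and invariant. The separation is Theorem \ref{separation}.

Let $y_j\to y$. Along a subsequence the coefficients converge almost everywhere. Take bases of the spaces $\EE_n$ for $y_j$ that are orthonormal at time $0$. By Lemma \ref{uniform}(i), (P1) and (P3), they converge along a further subsequence to $n+1$ independent entire solutions for $y$, whose span takes values in $K_n$. By Corollary \ref{asymptotics}(ii), this span is $\EE_n$. So $E_n(y_j)\to E_n(y)$. The same argument for the adjoint equation gives $F_n(y_j)\to F_n(y)$. The intersections $W_n=E_n\cap F_{n-1}$ are transversal, so they converge too.

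In the periodic case, uniqueness gives $p_n(t+T)=\alpha_np_n(t)$. The set $\{\sch=n\}$ is the disjoint union of two relatively closed sets, corresponding to $\sigma=1$ and $\sigma=-1$. The continuous curve $p_n(t)$ stays in one of them, so $\alpha_n>0$. The strict ordering follows from Theorem \ref{separation}, and completeness from Theorem \ref{complete}.
\end{proof}

\section{Controllability and nonlinear parabolic equations}

We first apply Theorem \ref{main} to control. Put $H(T)=T^{-1}\log^2(e/T)$.

\begin{theorem}\label{control}
Assume {\rm(A)}, and let $\omega\subset(0,1)$ have positive measure. There are $\beta=\beta(\Lambda)\in(0,1)$ and $C_\omega=C_\omega(\Lambda,\omega)$ such that, for $0<T\le1$, every solution of \eqref{eq} satisfies
\begin{align}
\norm{u(T)}&\le e^{C_\omega H(T)}\norm{u(T)}_{L^2(\omega)}^\beta\norm{u(0)}^{1-\beta},\label{interp}\\
\norm{u(T)}&\le e^{C_\omega H(T)}\norm u_{L^2((0,T)\times\omega)}.\label{obs}
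\end{align}
Consequently, for every $u_0\in X$ there is a control $g\in L^2((0,T)\times\omega)$, of norm at most $e^{C_\omega H(T)}\norm{u_0}$, such that the solution of
\[
u_t=(au_x+b_1u)_x+b_2u_x+b_0u+g\mathbf 1_\omega,\qquad u(0)=u_0,
\]
with the same boundary conditions, satisfies $u(T)=0$.
\end{theorem}

\begin{proof}
By Lebesgue's density theorem there is an interval $J\subset(0,1)$, of length $r$, with $|\omega\cap J|\ge7r/8$. Assume $u(0)\ne0$, and put $F=\log(\norm{u(0)}/\norm{u(T)})$. We have
\[
\NN^2T\le2F+2H(T),\qquad\NN\log(1/r)\le\NN^2T+T^{-1}\log^2(1/r).
\]
So \eqref{order} gives $\norm{u(T)}\le e^{CF+C_\omega H(T)}\norm{u(T)}_{L^2(\omega)}$. Substituting the value of $F$ yields \eqref{interp}, with $\beta=1/(1+C)$.

We pass to \eqref{obs} by the usual iteration over shrinking time intervals; compare \cite{PW}. Fix $\lambda\in(1-\beta,1)$. Put $t_j=\lambda^jT$, $\tau_j=t_j-t_{j+1}$ and $O=\norm u_{L^2((0,T)\times\omega)}$. The upper half of $[t_{j+1},t_j]$ contains a time $t$ with $\norm{u(t)}_{L^2(\omega)}^2\le2O^2/\tau_j$. Apply \eqref{interp} on $[t_{j+1},t]$, and use $\norm{u(t_j)}\le\norm{u(t)}$. After enlarging $C_\omega$, we obtain
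\[
\norm{u(t_j)}\le\exp\big(C_\omega(j+1)^2\lambda^{-j}H(T)\big)\,O^\beta\norm{u(t_{j+1})}^{1-\beta}.
\]
Iterate this inequality, starting from $j=0$. The series $\sum_j(j+1)^2((1-\beta)/\lambda)^j$ converges, and $\norm{u(t_j)}\le\norm{u(0)}$. In the limit we get \eqref{obs}.

Finally, \eqref{obs} for the adjoint equation is equivalent, by the standard duality argument, to the existence of the control with the stated bound.
\end{proof}

\begin{remark}
A time-independent density $\varrho(x)$ in front of $u_t$, bounded above and away from zero, is removed by the change of variable $x\mapsto\int_0^x\varrho$ and a rescaling. Thus the theorem extends the null controllability result of \cite{AE} to time-dependent coefficients. For regular coefficients the cost of the control is known to be at most $e^{C/T}$ \cite{FI}. We do not know whether our additional logarithmic factor is needed.
\end{remark}

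We end with the quasilinear equation
\begin{equation}\label{quasi}
u_t=\big(A(t,x,u,u_x)\big)_x+f(t,x,u,u_x),\qquad0<x<1,
\end{equation}
with the boundary condition $u=0$ or the no-flux condition $A(t,x,u,u_x)=0$. We assume that $A(t,x,u,p)$ and $f(t,x,u,p)$ are measurable in $(t,x)$, bounded when $u=p=0$, and Lipschitz in each of $u$ and $p$ with constant $\Lambda$. We also assume that
\[
A(t,x,u,p)-A(t,x,u,p')\ge\Lambda^{-1}(p-p')\qquad\text{for }p>p'.
\]
Solutions are weak solutions in the same class as before.

\begin{theorem}\label{nonlinear}
\begin{itemize}
\item[\rm(i)] Two solutions of \eqref{quasi} with different initial values are different at every later time, and cannot approach each other faster than exponentially. At each positive time their graphs meet at finitely many points, and the number of these points in $\Omega$ is nonincreasing.
\item[\rm(ii)] Suppose that $A$ and $f$ are $T$-periodic in $t$ and that the no-flux condition is imposed. Then every solution that is bounded in $X$ for $t\ge0$ converges, uniformly in $x$ as $t\to\infty$, to a $T$-periodic solution.
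\end{itemize}
\end{theorem}

\begin{proof}
The difference of two solutions solves an equation \eqref{eq} whose coefficients are difference quotients of $A$ and $f$. These satisfy (A), so (i) follows from Theorem \ref{main}.

For (ii), note first that a nontrivial solution $w$ of \eqref{eq} with the no-flux condition has $w(t,0)\ne0$ for all large $t$. Indeed, $\sch(w(t))$ is eventually equal to a constant $n$. By Theorem \ref{main}(ii), $w(t)$ then has at most $n$ zeros in $[0,1]$, and its sign changes already account for $n$ interior zeros.

Let $u$ be a bounded solution of \eqref{quasi}, and put $w_k(t)=u(t+kT)-u(t)$. Each $w_k$ solves an equation of class (A), and the initial values $w_k(0)$ are bounded in $X$. By (P1), the sequence $w_k(t)$ is precompact in $C[0,1]$ for each $t>0$. In particular, $\{u(kT)\}$ is precompact in $X$.

If $w_1\equiv0$, then $u$ is periodic. Otherwise $w_1(t,0)$ has a fixed sign for large $t$. Since $w_{k+1}(t,0)-w_k(t,0)=w_1(t+kT,0)$, the sequence $w_k(t,0)$ is eventually monotone for each $t>0$. Hence it converges.

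Suppose that $u(k_jT)$ converges in $X$, with $k_j\to\infty$. By the linear estimates for differences, $u(\cdot+k_jT)$ converges to a solution $\tilde u$, in the energy norm on bounded time intervals and uniformly in $x$ for $t>0$. The boundary value $(\tilde u-u)(t,0)=\lim_kw_k(t,0)$ does not depend on the subsequence. So the difference of two such limits vanishes at $x=0$ for all $t>0$. By the observation above, that difference is zero.

Thus $u(kT)$ converges in $X$, and the limiting solution $\tilde u$ is $T$-periodic. By (P1), $u(t)-\tilde u(t)\to0$ uniformly in $x$.
\end{proof}

\end{document}
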